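\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\bG}{\bar{G}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}

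\title[A splitting of $\TMF\wedge\TMF$]{A splitting of the ring of cooperations for periodic topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine $\TMF\wedge\TMF$ and $\TMF\wedge\tmf$ as $\TMF$-modules at every prime. At the prime $2$, each is a countable wedge of copies of
$\TMF\vee\TMF_0(5)\vee\TMF_0(3)\vee\Sigma^{16}\TMF_0(3)\vee\Sigma^{32}\TMF_0(3)$.
This gives the whole $E_1$-term of the $\tmf$-resolution with $\Delta$ inverted. We also determine exactly which families of isogenies detect $2$-primary $\TMF_*\TMF$ in a product of copies of $\pi_*\TMF_0(N)$, and show that these families remain faithful with arbitrary coefficients. The levels $5^j$ and $3\cdot 5^j$ suffice. The levels $3^j$ and $5^j$ do not, contrary to a theorem of Behrens, Ormsby, Stapleton, and Stojanoska.
\end{abstract}

\maketitle
\tableofcontents

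\section{Introduction}

The $E_1$-term of the Adams resolution based on a ring spectrum $E$ consists of the homotopy groups of smash powers of $E$. Any use of such a resolution therefore starts with $E\wedge E$. At height one the answers are classical. Adams and Clarke \cite{AC} showed that $\mathrm{KU}_*\mathrm{KU}$ is free over $\mathrm{KU}_*$, and Mahowald's $\mathrm{bo}$-resolution \cite{Mah} rests on a splitting of $\mathrm{bo}\wedge\mathrm{bo}$.

At height two, Behrens, Ormsby, Stapleton, and Stojanoska \cite{BOSS} studied $2$-primary $\tmf$-cooperations by mapping them to topological modular forms with level structure. They found two finite pieces of $\tmf\wedge\tmf$ which give connective covers of $\TMF_0(3)$ and $\TMF_0(5)$, the first going back to Davis, Mahowald, and Rezk \cite{MR,DM}. Their Theorem~7.1 asserts that the isogenies of $3$-power and $5$-power degree give an injection
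\begin{equation}\label{eq:BOSS}
\TMF_*\TMF\longrightarrow\prod_{i\in\ZZ,\ j\ge 0}\pi_*\TMF_0(3^j)\times\pi_*\TMF_0(5^j).
\end{equation}
They leave open the problem of a closed form for the cooperations. We give one in the periodic case, and we find the exact conditions under which a map like \eqref{eq:BOSS} is injective.

Fix a prime $p$ and localize everything at $p$. Let $F$ denote either $\TMF\wedge\TMF$ or $\TMF\wedge\tmf$, regarded as a $\TMF$-algebra through the left factor. Let $I$ be the set of pairs $\gamma=(d,N)$ with $d$ a positive unit of $\ZZ_{(p)}$ and $N$ a positive integer prime to $p$. The Adams operation $[d]$ and the universal cyclic isogeny of degree $N$ give a map of $\TMF$-algebras
\[ \Psi_\gamma\colon F\longrightarrow\TMF_0(N). \]
For $\Sigma\subseteq I$, write $\Psi_\Sigma$ for the product of the $\Psi_\gamma$ with $\gamma\in\Sigma$. The map \eqref{eq:BOSS} comes from the set of all $(3^i,3^j)$ and $(5^i,5^j)$. We write $T^{(\infty)}$ for a countably infinite wedge of copies of $T$.

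\begin{thm}\label{thm:A}
There are equivalences of $\TMF$-modules
\[ F\simeq\bigvee_{(d,N)\in I}\TMF_0(N)\simeq T_p^{(\infty)}, \]
where
\begin{align*}
T_2&=\TMF\vee\TMF_0(5)\vee\TMF_0(3)\vee\Sigma^{16}\TMF_0(3)\vee\Sigma^{32}\TMF_0(3),\\
T_3&=\TMF\vee\Sigma^{36}\TMF\vee\TMF_0(2)\vee\Sigma^4\TMF_0(2),\\
T_p&=\TMF\vee\Sigma^4\TMF\vee\dots\vee\Sigma^{20}\TMF\qquad(p\ge5).
\end{align*}
For every $n\ge1$, the modules $\TMF^{\wedge(n+1)}$ and $\TMF\wedge\overline{\tmf}^{\wedge n}$ are also equivalent to $T_p^{(\infty)}$. Here $\overline{\tmf}$ is the cofiber of the unit.
\end{thm}

The homotopy groups of the summands are known \cite{Bau,MR,BO}, so this computes $\TMF_*\TMF$ as a $\TMF_*$-module, torsion included. In particular, at $p=2$ the two level structures seen in low degrees in \cite{BOSS} are the only ones needed.

Now let $p=2$. Let $\mathcal H$ be the ring of Hurwitz quaternions, and $\MS=(\mathcal H\otimes\ZZ_2)^\times$ the Morava stabilizer group. For $\Sigma\subseteq I$, let $\Gamma_\Sigma\subset\MS$ be the set of elements $d\alpha$, where $(d,N)\in\Sigma$ and $\alpha\in\mathcal H$ has norm $N$ and is divisible by no integer greater than $1$.

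\begin{thm}\label{thm:B}
For $p=2$ and any $\Sigma\subseteq I$, the following are equivalent.
\begin{enumerate}
\item $\Psi_\Sigma$ is injective on $\pi_3$.
\item $\Psi_\Sigma$ is injective on $\pi_*$.
\item For every $\TMF$-module $P$, the map
\[ \pi_*(F\wedge_{\TMF}P)\to\prod_{(d,N)\in\Sigma}\pi_*(\TMF_0(N)\wedge_{\TMF}P) \]
is injective.
\item $\Gamma_\Sigma\cap K$ is dense in $K$ for each of $K=\MS$, $\ZZ_2[i]^\times$, and $\ZZ_2^\times$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:C}
Let $p=2$, and let $\mathcal L$ be a set of odd primes.
\begin{enumerate}
\item If $\mathcal L$ is finite, the set of pairs $(\ell^i,\ell^j)$ with $\ell\in\mathcal L$ never satisfies these conditions. In particular, \eqref{eq:BOSS} is not injective.
\item The set of pairs $(5^i,5^j)$ and $(5^i,3\cdot5^j)$ satisfies them. Thus
\[ \TMF_*\TMF\hookrightarrow\prod_{i\in\ZZ,\ j\ge0}\pi_*\TMF_0(5^j)\times\pi_*\TMF_0(3\cdot5^j). \]
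\item The set of all $(d,N)$ involving only primes in $\mathcal L$ satisfies them if and only if $\mathcal L$ contains a prime $\equiv5\pmod 8$ and a prime $\equiv3\pmod4$.
\end{enumerate}
\end{cor}

The proof of \cite[Thm.~7.1]{BOSS} uses that the quasi-isogenies of $3$-power degree and those of $5$-power degree together have dense image in $\MS/G_{24}$. These two groups generate a dense subgroup, but their union misses the open set of elements of norm $7$ modulo $8$. Multiplying $\nu$ by an approximation to the characteristic function of that set gives a nonzero element in the kernel of \eqref{eq:BOSS}.

Our results reach the connective spectrum only after inverting the discriminant in the left factor. They compute $\tmf_*\tmf[\Delta^{-24}]$, and show that at $p=2$ the kernel of $\Psi_\Sigma$ on $\tmf_*\tmf$ is the $\Delta^{24}$-power torsion exactly when (4) holds. We do not describe that torsion. The splittings depend on choices, and we do not claim that they are multiplicative.

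The closest earlier result toward Theorem~\ref{thm:A} is due to Behrens, Bhattacharya, and Culver \cite{BBC}. They decompose the $v_2$-localized homology of $\overline{\tmf}^{\wedge n}$ over $A(2)_*$, and so compute the $E_2$-term of a localized Adams spectral sequence for the spectra considered here. Baker \cite{Bak95} and Laures \cite{Lau} describe elliptic cooperations by two-variable modular forms, and Baker \cite{Bak00} extends the Adams--Clarke theorem to localized Johnson--Wilson theories. The $K(1)$-local cooperations of $\tmf$ are computed in \cite{CV}, and $K(2)$-local descriptions by double cosets appear in \cite{GHMR,BOSS}. Meier \cite{Mei} splits many individual spectra with level structure. We take from \cite{BOSS} the idea of detecting cooperations by isogenies. Our route from detection to projectivity is a form of the Raynaud--Gruson criterion \cite{RG}, and the last algebraic step is a theorem of Bass \cite{Bass}.

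\subsection{A tour of the paper}
Section~\ref{sec:review} describes the homotopy sheaf $\B$ of $F$ on the moduli stack of elliptic curves.

Section~\ref{sec:lift} shows that modular functions with level structure lift to homotopy. This lets us realize maps of sheaves by maps of $\TMF$-modules.

Section~\ref{sec:dense} shows that isogenies are dense in every fiber of $\Spec\B$. At a supersingular point one must keep track of stabilizers.

Section~\ref{sec:alg} uses this density to split $\B$, and Section~\ref{sec:top} realizes the splitting and proves Theorem~\ref{thm:A}.

Section~\ref{sec:faithful} proves Theorem~\ref{thm:B} and Corollary~\ref{cor:C}.

\subsection{Notation and conventions}
We write $\add(W)$ for the class of retracts of finite sums of copies of $W$, and use $W^{(\infty)}$ for countable direct sums as well as wedges. The stabilizer of $x$ in a group $G$ is $G_x$. Functions and continuous functions are denoted by $\Map$ and $\Map^c$. Products of stacks over the moduli stack $\M$ are written $Y\times Y'$.

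\section{Recollections on topological modular forms}\label{sec:review}

\subsection{Even covers}
Let $\M$ be the moduli stack of smooth elliptic curves over $\ZZ_{(p)}$. Its coarse space is $\Spec R$, where $R=\ZZ_{(p)}[j]$. By Mathew and Meier \cite{MM}, global sections identify quasi-coherent $\OO^{top}$-modules on $\M$ with $\TMF$-modules, and the descent spectral sequence of such a module has a horizontal vanishing line at a finite page. Thus equivalences are detected on homotopy sheaves, and permanent cycles are represented by homotopy classes. The function $j$ is a permanent cycle, and so is $\Delta^e$, where $e=8,3,1$ for $p=2$, $p=3$, $p\ge5$ respectively \cite{Bau}.

Call a quasi-coherent sheaf on $\M$ \emph{even} if $[-1]$ acts trivially on it. An \emph{even cover} is a finite \'etale map $Y\to\M$ for which the pushforward $\OO_Y$ of the structure sheaf is even. We put $\TMF(Y)=\OO^{top}(Y)$. An even cover is \emph{free} if it is nonempty and $\Aut(C)/\pm1$ acts freely on each geometric fiber $Y_C$.

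Each $\M_0(N)$ is an even cover. For $N=4$ and $N=9$ it is free, because $x^2+1$ and $x^2\pm x+1$ have no roots modulo $N$. One of these two levels is prime to $p$.

\subsection{Local structure}\label{sec:local}
Let $\pp$ be a prime of $R$, let $C$ be the corresponding geometric point of $\M$, and let $R'$ be the completed strict henselization of $R$ at $\pp$. Then
\[ \M\times_R R'\simeq[\Spec S/G],\qquad G=\Aut(C), \]
where $S$ is the completed strict local ring of $\M$ at $C$. The group $\bG=G/\pm1$ acts on $S$ with invariants $R'$. An even sheaf $\mathcal F$ gives a module $\mathcal F_S$ over the skew group ring $S[\bG]$. For example, $(\OO_Y)_S=\Map(Y_C,S)$. If $\mathcal V$ is coherent and even, flat base change gives
\[ \Hom(\mathcal V,\mathcal F)\otimes_RR'=\Hom_{S[\bG]}(\mathcal V_S,\mathcal F_S). \]
The order of $\bG$ is invertible in $S$ unless $p\le3$ and $C$ is supersingular.

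\begin{lem}\label{lem:add}
Let $Y$ and $Y'$ be even covers, and suppose $Y$ has a free component. If $p\le3$, suppose also that the permutation module $\ZZ_{(p)}[Y'_C]$ lies in $\add(\ZZ_{(p)}[Y_C])$ for the supersingular curve $C$. Then $\OO_{Y'}\in\add(\OO_Y)$.
\end{lem}

\begin{proof}
We need the identity to lie in the image of
\[ \Hom(\OO_Y,\OO_{Y'})\otimes_R\Hom(\OO_{Y'},\OO_Y)\to\End(\OO_{Y'}). \]
This can be checked over each $R'$. If $|\bG|$ is invertible in $S$, then $(\OO_{Y'})_S$ is projective over $S[\bG]$, while $S[\bG]$ is a summand of $(\OO_Y)_S$. The remaining case is the hypothesis.
\end{proof}

\subsection{The sheaf of cooperations}\label{sec:B}
Let $\mathcal N=\M$ if $F=\TMF\wedge\TMF$, and let $\mathcal N$ be the stack of Weierstrass cubics if $F=\TMF\wedge\tmf$. The map from $\mathcal N$ to the stack $\M_{fg}$ of formal groups is affine, and its pushforward algebra corresponds to the $\mathrm{MU}$-homology of $\TMF$ or $\tmf$ \cite[\S5]{Mat}. By Landweber exactness, the odd homotopy sheaves of $F$ vanish and the even ones are $\B\otimes\omega^{t}$, where
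\[ \Spec_\M\B=\M\times_{\M_{fg}}\mathcal N. \]
The sheaf $\B$ is even. It is also flat. Indeed, a cubic whose formal group has height at most two is smooth, nodal, or of characteristic zero, and these loci are flat over $\M_{fg}$.

For a geometric point $C$ of $\M$, let $X_C$ be the set of points of the fiber of $\Spec\B$. These are the isomorphism classes of pairs $(C',\phi)$ with $C'$ in $\mathcal N$ and $\phi\colon\widehat C\cong\widehat C'$. If $C$ is supersingular, then $X_C$ is a profinite $G$-set, and Serre--Tate and Lubin--Tate theory identify the completion of $\B_S$ equivariantly as
\begin{equation}\label{eq:complete}
\B_S^\wedge\cong\Map^c(X_C,S),\qquad S=\WW(\bar\FF_p)[[u_1]].
\end{equation}

The maps $\Psi_\gamma$ are constructed in \cite[\S4.1]{BOSS}; see \cite{Dav} for a full treatment of the functoriality in isogenies. Write $\OO_\gamma=\OO_{\M_0(N)}$ for $\gamma=(d,N)$. On homotopy sheaves, $\Psi_\gamma$ induces the map $\psi_\gamma\colon\B\to\OO_\gamma$ of restriction along
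\[ (C,H)\longmapsto(C/H,\ d\,\widehat\pi_H), \]
where $\pi_H\colon C\to C/H$ is the quotient map. Let $D_\Sigma\subseteq X_C$ be the set of points so obtained from $\gamma\in\Sigma$.

Distinct pairs $(d,H)$ give distinct points of $X_C$. This is because formal completion is faithful on homomorphisms of elliptic curves, and a quasi-isogeny of degree prime to $p$ is uniquely a positive rational multiple of a cyclic isogeny. So the fiber $\M_0(N)_C$ is identified, as a $G$-set, with $D_{\{\gamma\}}$.

\section{Lifting modular functions}\label{sec:lift}

The goal of this section is the following.

\begin{prop}\label{prop:lift}
For every even cover $Y$, the map $\pi_0\TMF(Y)\to H^0(Y,\OO)$ is surjective. For even covers $Y$ and $Y'$, every map of sheaves $\OO_Y\to\OO_{Y'}$ is induced by a $\TMF$-module map $\TMF(Y)\to\TMF(Y')$.
\end{prop}

We need one auxiliary cover. Let $m=3,2,6$ for $p=2$, $p=3$, $p\ge5$ respectively, and let $Z\to\M$ be the $\mu_m$-torsor of $m$th roots $\delta$ of $\Delta$. It is even, since $\delta$ has even weight $12/m$.

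\begin{lem}\label{lem:Z}
The class $\delta^e$ is a permanent cycle, and
$\TMF(Z)\simeq\bigvee_{i=0}^{m-1}\Sigma^{24ei/m}\TMF$.
\end{lem}

\begin{proof}
Put $y=\delta^e$. Its $m$th power $\Delta^e$ is an invertible permanent cycle. If $y$ survives to $E_r$, then it is a unit there and $my^{m-1}d_ry=0$, so $d_ry=0$. Since $e$ is prime to $m$, the classes $1,y,\dots,y^{m-1}$ form a basis of the graded homotopy sheaf of $\TMF(Z)$ over that of $\TMF$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
The trace pairing makes $\TMF(Y)$ self-dual, so $\Hom_{\TMF}(\TMF(Y),\TMF(Y'))\simeq\TMF(Y\times Y')$. The second statement therefore follows from the first. For $p\ge5$ there is no higher cohomology, so assume $p\le3$.

Put $A=H^0(Y,\OO)$. If all of $A$ survives to $E_r$, then $d_r$ is a derivation from $A$ to a module killed by a power of $p$. It thus suffices to show that at each closed point of $\Spec A/p$, the module $\Omega_{A/\ZZ_{(p)}}$ is generated by differentials of permanent cycles.

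We first find a free cover $Y_1$ such that the proposition holds for $Y'=Y\times Y_1$. For $p=3$ take $Y_1=\M_0(4)$. Then $Y'$ has no higher cohomology. For $p=2$ take $Y_1=\M_0(3)\times Z$. In the usual coordinates $\Delta=a_3^3(a_1^3-27a_3)$, so $\delta/a_3$ is a unit of weight one with cube $a_1^3-27a_3$. Normalizing this unit to $1$ shows that $Y_1$ is free, with coarse space
\[ \Spec\ZZ_{(2)}[u,(u^3-1)^{-1}],\qquad u=a_1a_3/\delta. \]
The form $a_1a_3\Delta^{-3}$ is a permanent cycle for $\TMF_0(3)$, by the exact sequence describing $\pi_*\TMF_0(3)$ in \cite[\S4]{MR}. Hence so is $u=a_1a_3\Delta^{-3}\cdot\delta^8$. The coarse space of $Y'$ is \'etale over that of $Y_1$, so $du$ generates its differentials. This proves the claim.

Put $A'=H^0(Y',\OO)$. The norm $A'\to A$ takes permanent cycles to permanent cycles. Indeed, $\Omega^\infty\OO^{top}$ is an \'etale sheaf of $E_\infty$-monoids under multiplication, so it has transfers along finite \'etale maps, given locally by multiplying over the fiber. Thus every norm from $A'$ is a permanent cycle.

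At an ordinary point of $\Spec A/p$, the ring $A$ is \'etale over $R$, and $dj$ generates $\Omega_{A/\ZZ_{(p)}}$. To treat the supersingular points, extend scalars along a finite \'etale local extension of $\ZZ_{(p)}$ over whose residue field all supersingular points of $\Spec A'$ are rational. This is harmless, since it tensors the spectral sequence with a nonzero free module.

Let $y$ be a supersingular point of $Y$. The completed strict local ring of $A$ at $y$ is $S^{\bG_y}$. Choose $a\in A'$ which is a local coordinate at one point above $y$ and is nonzero at the others. Since $Y'$ is free, the norm $f$ of $a$ vanishes to order $|\bG_y|$ in $S/p=\bar\FF_p[[u_1]]$. By Weierstrass preparation, $S$ is free of rank $|\bG_y|$ over $\WW(\bar\FF_p)[[f]]$. This last ring is normal and $\bG_y$ acts faithfully on $S$, so it equals $S^{\bG_y}$. Hence $df$ generates $\Omega_{A/\ZZ_{(p)}}$ at $y$.
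\end{proof}

In particular, if $\OO_{Y'}\in\add(\OO_Y)$, then $\TMF(Y')\in\add(\TMF(Y))$. Lifts of an inclusion and a retraction compose to a map which is an isomorphism on homotopy sheaves.

\section{Density of isogenies}\label{sec:dense}

\subsection{Supersingular fibers}

\begin{defn}\label{def:dense}
A set $\Sigma\subseteq I$ is \emph{dense} if the following holds for every supersingular $C$ and every $x\in X_C$. Each neighborhood of $x$ contains a point $y\in D_\Sigma$ such that the $p$-part of $|G_x|$ divides $|G_y|$.
\end{defn}

\begin{lem}\label{lem:full}
For supersingular $C$, every neighborhood of $x\in X_C$ contains a point $y\in D_I$ with $G_y=G_x$. In particular, $I$ is dense.
\end{lem}

\begin{proof}
Represent $x$ by $(C',\phi)$. For each $g\in G_x$ there is $g'\in\Aut(C')$ with $\phi g=g'\phi$. By Tate's theorem, $\Hom(\widehat C,\widehat C')=\Hom(C,C')\otimes\ZZ_p$. These linear equations on $\phi$ are defined over $\ZZ$, so $\phi$ is a limit of solutions in $\Hom(C,C')\otimes\ZZ_{(p)}$. A solution close to $\phi$ has degree prime to $p$, and gives a point $y\in D_I$ fixed by $G_x$. Points close to $x$ have stabilizer contained in $G_x$.
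\end{proof}

The next lemma plays the role of the open covering lemma in \cite[\S7.1]{BOSS}. Let $B^0$ be the $S[\bG]$-module of locally constant functions $X_C\to S$.

\begin{lem}\label{lem:partition}
Let $C$ be supersingular.
\begin{enumerate}
\item $B^0$ is a filtered union of modules $\Map(X',S)$, where $X'$ is a finite quotient of $X_C$, each of whose stabilizers is the stabilizer of a point of $X_C$.
\item If $\Sigma$ is dense, then for each such module there is a finite $\Sigma_0\subseteq\Sigma$ for which $\Map(X',S)\to\Map(D_{\Sigma_0},S)$ is split injective.
\item For every finite $\Sigma_0\subset I$, the map $B^0\to\Map(D_{\Sigma_0},S)$ is split surjective.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that any profinite $G$-set has a $G$-stable partition into clopen blocks, each containing a point fixed by the stabilizer of the block. Induct on $|G|$. If there is a fixed point, use one block. Otherwise, each point $x$ has a $G_x$-stable clopen neighborhood $U$ with $gU\cap U=\emptyset$ for $g\notin G_x$. Finitely many of the sets $GU$ form a cover, say $GU_1,\dots,GU_n$. Apply the inductive hypothesis to $U_i\setminus\bigcup_{l<i}GU_l$, with the action of the proper subgroup $G_{x_i}$, and translate. This proves the claim.

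Applying the claim to one block in each orbit of a given $G$-stable partition shows that such partitions are cofinal. We take $X'$ to be the set of blocks of such a partition, which proves (1).

For (2), choose one block $U$ in each orbit. Density gives $y\in U\cap D_\Sigma$ such that $G_y$ has index prime to $p$ in $G_U$. The map $\Map(G/G_U,S)\to\Map(G/G_y,S)$ is split by averaging. Now sum over the orbits.

For (3), choose disjoint clopen neighborhoods of the points of $D_{\Sigma_0}$ which are permuted by $G$. Extend a function on $D_{\Sigma_0}$ to be constant on each of these and zero elsewhere.
\end{proof}

\subsection{The other fibers}

\begin{lem}\label{lem:zariski}
Let $\Sigma$ be dense, and let $C$ be a geometric point of $\M$ which is not supersingular. A function on the fiber of $\Spec\B$ over $C$ which vanishes on $D_\Sigma$ is zero.
\end{lem}

\begin{proof}
We use only that $N$ is unbounded on $\Sigma$. This holds because otherwise, at a supersingular curve, the quasi-endomorphisms coming from $\Sigma$ would lie on finitely many lines in the quaternion algebra.

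Suppose first that $C$ is ordinary of characteristic $p$. The fiber is the Igusa tower, with or without its cusps. By Igusa's theorem \cite[\S12.6]{KM}, this is an inverse limit of smooth irreducible curves, each finite over an open subset of the projective $j$-line. A nonzero function therefore vanishes above only finitely many $j$-invariants. There are at least $N$ cyclic subgroups $H\subset C$ of order $N$. For fixed $C'$, only $O(\sqrt N)$ of them have $C/H\cong C'$, since the degree is a positive definite form on the lattice $\Hom(C,C')$, of rank at most two. So $D_\Sigma$ meets infinitely many $j$-invariants.

In characteristic zero we may assume $C=\mathbb C/L$. The fiber is the $(c_4,c_6)$-plane or its open subset $\Delta\ne0$. A function $P$ on it is a finite sum of modular forms $P_t$ of distinct weights $t$, meromorphic at the cusp. Its value on the lattice $z^{-1}(\ZZ+\ZZ\tau)$ is $\sum_t z^tP_t(q)$, where $q=e^{2\pi i\tau}$.

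Suppose $P\ne0$. Where this sum vanishes, its two largest terms have comparable size. For small $q$, each nonzero $|P_t(q)|$ is comparable to a power of $|q|$. Hence there are a constant $c>1$ and a finite set $\mathcal A\subset\QQ$ such that each zero with $q$ small satisfies
\[ c^{-1}\le|z|\,|q|^{-\alpha}\le c\qquad\text{for some }\alpha\in\mathcal A. \]

Complete a primitive vector $v\in L$ to a basis $v,w$ with $\mathrm{Im}(w/v)>0$, and put $q_v=e^{2\pi iw/v}$. Then $|q_v|=\exp(-2\pi\,\mathrm{area}(L)/|v|^2)$. For $(d,N)\in\Sigma$, the subgroup generated by $v/N$ gives the point of $D_\Sigma$ with $z=dN/v$ and $q=q_v^N$.

Choose $|\mathcal A|+1$ primitive vectors, any two of whose lengths differ by a factor greater than $c^2$. If $P$ vanishes on $D_\Sigma$, then for each $(d,N)\in\Sigma$ with $N$ large, two of these vectors $v,v'$ have the same $\alpha$. Thus
\[ c^{-2}\le|v'/v|\cdot|q_{v'}/q_v|^{N\alpha}\le c^2. \]
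For $\alpha=0$ this contradicts the choice of vectors. For $\alpha\ne0$ it fails for large $N$, since $|q_v|\ne|q_{v'}|$.
\end{proof}

\section{The algebraic splitting}\label{sec:alg}

By Lemma~\ref{lem:full}, we can choose a finite disjoint union $Y$ of stacks $\M_0(N)$, one of them free, such that for each supersingular $C$ every stabilizer in $X_C$ is a stabilizer in $Y_C$. Put $W=\OO_Y$. Since $\M_0(N)_C$ embeds in $X_C$, Lemma~\ref{lem:add} shows that every $\OO_\gamma$ lies in $\add(W)$. For finite $\Sigma_0\subset I$, write $\psi_{\Sigma_0}\colon\B\to\OO_{\Sigma_0}$ for the product of the maps $\psi_\gamma$.

\begin{thm}\label{thm:alg}
There is an isomorphism $\B\cong W^{(\infty)}$. Moreover:
\begin{enumerate}
\item If $\Sigma$ is dense, then for each $n$ there is a finite $\Sigma_0\subseteq\Sigma$ such that $\psi_{\Sigma_0}$ is split injective on the sum $W^n$ of the first $n$ summands.
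\item For each finite $\Sigma_0\subset I$, the map $\psi_{\Sigma_0}$ is split surjective.
\end{enumerate}
\end{thm}

We translate this into module theory. The ring $\Lambda=\End(W)$ is a finite $R$-algebra, so it is Noetherian. The functor $h=\Hom(W,-)$ takes even sheaves to right $\Lambda$-modules. It preserves direct sums, and identifies $\add(W)$ with the finitely generated projective modules. It also detects isomorphisms: since $Y$ has a free component, $\mathcal F_S$ is a natural summand of $h(\mathcal F)\otimes_RR'$. Put
\[ M=h(\B),\qquad M_\gamma=h(\OO_\gamma),\qquad M_{\Sigma_0}=h(\OO_{\Sigma_0}). \]
In the notation of Section~\ref{sec:local}, let $\Lambda'$, $M'$, $M'_\gamma$, and $M'_{\Sigma_0}$ be the base changes to $R'$.

\begin{lem}\label{lem:point}
For every prime $\pp$ of $R$ and every simple left $\Lambda'$-module $L$:
\begin{enumerate}
\item[(a)] $\Tor_i^{\Lambda'}(M',L)=0$ for $i>0$;
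\item[(b)] $M'\otimes_{\Lambda'}L\to\prod_{\gamma\in\Sigma}M'_\gamma\otimes_{\Lambda'}L$ is injective if $\Sigma$ is dense;
\item[(c)] $M'\otimes_{\Lambda'}L\to M'_{\Sigma_0}\otimes_{\Lambda'}L$ is surjective if $\Sigma_0$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Write $h'=\Hom_{S[\bG]}(W_S,-)$, so that $M'=h'(\B_S)$.

\emph{Suppose that $C$ is not supersingular.} Then $|\bG|$ is invertible in $S$, the module $W_S$ is a projective generator, and $h'$ is a Morita equivalence. The module $\B_S$ is flat over $S$, hence over $S[\bG]$. This gives (a).

Let $k$ be the residue field of $S$. Under the Morita equivalence, $L$ corresponds to a simple right $k[\bG]$-module $V$, and
\[ h'(Q)\otimes_{\Lambda'}L\cong V\otimes_{k[\bG]}(Q\otimes_Sk) \]
naturally in $Q$. The functor $V\otimes_{k[\bG]}-$ is exact and preserves products. So (b) follows from Lemma~\ref{lem:zariski}. Statement (c) holds because the points of $D_{\Sigma_0}$ are distinct points of an affine scheme.

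\emph{Suppose that $C$ is supersingular.} We show that $\B_S$ may be replaced by $B^0$. Write $R'=\WW(\bar\FF_p)[[z]]$. The image of the trace $S\to R'$ is an ideal containing $|\bG|$. It also contains an element not divisible by $p$, because $\bG$ acts faithfully on $S/p$. It therefore contains $a=p^c$ and $b=z^c$ for some $c\ge1$. Consequently $a$ and $b$ kill the higher cohomology of $\bG$ with coefficients in any $S[\bG]$-module.

Call a module $Q$ \emph{acyclic} if its Koszul complex
\[ 0\to Q\xrightarrow{(a,b)}Q^2\xrightarrow{(b,-a)}Q\to0 \]
is exact. If $\Phi$ is a half exact $R'$-linear functor and $a,b$ kill $\Phi(Q)$, then acyclicity of $Q$ forces $\Phi(Q)=0$. Indeed, both maps in the exact sequence $\Phi(Q)\to\Phi(Q)^2\to\Phi(Q)$ are zero.

Let $\widehat B=\Map^c(X_C,S)$, and let $B$ denote either $\B_S$ or $B^0$. By \eqref{eq:complete}, $\widehat B$ is the completion of $B$. The map $B\to\widehat B$ is injective. For $B=\B_S$, this is because every $\psi_\gamma$ factors through $\widehat B$, so an element of the kernel vanishes on the generic fiber by Lemma~\ref{lem:zariski}, and $\B_S$ is flat. Both $B$ and $\widehat B$ are flat over $R'$, and they agree modulo $(a,b)$. Hence $Q=\widehat B/B$ is acyclic.

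Taking $\Phi=H^1(\bG,\Hom_S(W_S,-))$ shows that $\Phi(Q)=0$. So $h'(Q)$ is acyclic as well. In particular $h'(Q)=(a,b)h'(Q)$, and the connecting map $h'(Q)\to\Phi(B)$ is zero. We obtain an exact sequence
\[ 0\to h'(B)\to h'(\widehat B)\to h'(Q)\to0. \]
Since $a$ and $b$ kill $L$, the same observation gives $\Tor_i^{\Lambda'}(h'(Q),L)=0$ for all $i\ge0$. Therefore
\[ \Tor_*^{\Lambda'}(M',L)\cong\Tor_*^{\Lambda'}(h'(\widehat B),L)\cong\Tor_*^{\Lambda'}(h'(B^0),L), \]
compatibly with the maps $\psi_\gamma$.

By Lemma~\ref{lem:partition}(1) and the choice of $Y$, the module $h'(B^0)$ is a filtered union of projectives $h'(\Map(X',S))$. This proves (a). Split injections remain injective after tensoring with $L$, so Lemma~\ref{lem:partition}(2) gives (b) on passing to the colimit. Lemma~\ref{lem:partition}(3) gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Fix a dense set $\Sigma$. We proceed in four steps.

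\emph{Step 1: $M$ is flat, and for every finitely generated left $\Lambda$-module $L$ the map}
\begin{equation}\label{eq:pure}
M\otimes_\Lambda L\to\prod_{\gamma\in\Sigma}M_\gamma\otimes_\Lambda L
\end{equation}
\emph{is injective.}
Since the $M_\gamma$ are projective, statements (a) and (b) of Lemma~\ref{lem:point} pass to extensions, and so hold for $\Lambda'$-modules of finite length. By faithful flatness of $R_\pp\to R'$, their analogues over $\Lambda$ hold for modules of finite dimension over the residue field $\kappa(\pp)$.

A finitely generated $L$ is an iterated extension of modules which are torsion-free over $R/\pp$, for various $\pp$. For such a module, the cokernel of $L\hookrightarrow L\otimes_R\kappa(\pp)$ is a union of finitely generated modules with smaller support. Noetherian induction now gives $\Tor_i^\Lambda(M,L)=0$ for all $L$ and all $i>0$. So $M$ is flat. Then $M\otimes_\Lambda L$ embeds in $M\otimes_\Lambda L\otimes_R\kappa(\pp)$, which proves the injectivity of \eqref{eq:pure} for these modules, and hence for all $L$.

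\emph{Step 2: given $x_1,\dots,x_n\in M$, there is an endomorphism of $M$ which fixes them and factors as}
\[ \theta\colon M\xrightarrow{\psi_{\Sigma_0}}M_{\Sigma_0}\to\Lambda^s\to M \]
\emph{for some finite $\Sigma_0\subseteq\Sigma$ and some $s$.}
Let $\mathcal D$ be the left $\Lambda$-module of maps $M\to\Lambda$ which factor through some such $\psi_{\Sigma_0}$. Put
\[ L=\Lambda^n/\{(\phi(x_1),\dots,\phi(x_n)):\phi\in\mathcal D\}. \]
The tuple $(x_1,\dots,x_n)$ defines an element of $M\otimes_\Lambda L$. Its image in $M_\gamma\otimes_\Lambda L$ is zero, as one sees by expanding $\psi_\gamma(x_i)$ in a dual basis for the projective module $M_\gamma$. By Step~1 the element is zero. This means that there are $y_l\in M$ and $\phi_l\in\mathcal D$ with $x_i=\sum_l y_l\phi_l(x_i)$ for all $i$. Take $\theta=\sum_l y_l\phi_l$.

\emph{Step 3: $M$ is projective.}
The module $M$ is countable, say $M=\{x_1,x_2,\dots\}$. Put $\theta_0=0$. By Step~2, choose $\theta_n$ inductively to fix $x_1,\dots,x_n$ and the finitely generated image of $\theta_{n-1}$. Then
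\[ \theta_n-\theta_{n-1}=\theta_{n+1}(\theta_n-\theta_{n-1}), \]
and $\theta_n-\theta_{n-1}$ kills any given element for large $n$. Factoring each $\theta_{n+1}$ through a finite free module, the formula $1=\sum_n(\theta_n-\theta_{n-1})$ exhibits $M$ as a retract of a free module.

\emph{Step 4: $M$ is free of infinite rank.}
By Lemma~\ref{lem:point}(c) and Nakayama's lemma, the finitely generated cokernel of $M\to M_{\Sigma_0}$ vanishes over every $R'$. So this map is surjective for every finite $\Sigma_0$. Since $\OO_{\Sigma_0}\in\add(W)$, statement (2) follows.

There are infinitely many choices of $d$ for each $N$, so $M$ surjects onto $\Lambda^n$ for every $n$. Hence $M/M\mathfrak a$ is not finitely generated for any proper two-sided ideal $\mathfrak a$. Bass \cite[\S3]{Bass} proves that over a Noetherian ring, a countably generated projective module with this property is free.

A basis of $M$ gives a map $W^{(\infty)}\to\B$, which is an isomorphism because $h$ detects isomorphisms. Finally, apply Step~2 to the first $n$ basis elements. The composite $\Lambda^n\to M\to M_{\Sigma_0}$ is then split injective, which is statement (1).
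\end{proof}

\section{The topological splitting}\label{sec:top}

\subsection{Realization}
Put $T=\TMF(Y)$, with $Y$ as in Section~\ref{sec:alg}.

\begin{thm}\label{thm:top}
There is an equivalence of $\TMF$-modules $F\simeq T^{(\infty)}$. Moreover:
\begin{enumerate}
\item If $\Sigma$ is dense, then for each $n$ there is a finite $\Sigma_0\subseteq\Sigma$ such that $\Psi_{\Sigma_0}$ is split injective on the first $n$ summands.
\item For each finite $\Sigma_0\subset I$, the map $\Psi_{\Sigma_0}$ is split surjective.
\end{enumerate}
\end{thm}

\begin{proof}
For a $\TMF$-module $P$, let $E_r(P)$ be the descent spectral sequence of $\Hom_{\TMF}(T,P)$. Composition gives a pairing $E_r(P)\otimes E_r(T)\to E_r(P)$, natural in $P$. We have
\[ E_2^{s,2t}(F)=\Ext^s(W,\B\otimes\omega^t). \]
Let $x_1,x_2,\ldots\in E_2^{0,0}(F)=M$ be the basis from Theorem~\ref{thm:alg}. We show that these are permanent cycles.

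Suppose they all survive to $E_r$. Composition with them gives an isomorphism $E_2(T)^{(\infty)}\cong E_2(F)$. By the Leibniz rule it commutes with the differentials before $d_r$, so it induces $E_r(T)^{(\infty)}\cong E_r(F)$. For a basis element $x$, we may thus write
\[ d_rx=\sum_{i=1}^n x_i\circ z_i,\qquad z_i\in E_r(T). \]
Apply Theorem~\ref{thm:alg}(1) to the dense set $I$. We get a finite $\Sigma_0$ and a map $\rho\colon\OO_{\Sigma_0}\to W^n$ such that $\rho\psi_{\Sigma_0}$ is the identity on $W^n$. By Proposition~\ref{prop:lift}, $\rho$ lifts to a map $\tilde\rho$ of $\TMF$-modules.

The map $\tilde\rho\Psi_{\Sigma_0}\colon F\to T^n$ sends $d_rx$ to $(z_1,\dots,z_n)$. It sends $x$ to an element of $\Hom(W,W^n)$, which is a permanent cycle by Proposition~\ref{prop:lift}. So every $z_i$ is zero, and $d_rx=0$.

The $x_i$ are therefore represented by maps $T\to F$. Their sum $T^{(\infty)}\to F$ is an isomorphism on homotopy sheaves, hence an equivalence.

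For (1), choose $\rho$ as above with $\Sigma_0\subseteq\Sigma$. Then $\tilde\rho\Psi_{\Sigma_0}$ restricts to a self-equivalence of $T^n$. For (2), a section of $\psi_{\Sigma_0}$ lands in some $W^n$, so it lifts by Proposition~\ref{prop:lift}. The composite of this lift with $\Psi_{\Sigma_0}$ is an equivalence.
\end{proof}

\subsection{Identification of the summands}
At $p=2$ the supersingular curve $C$ has endomorphism ring $\mathcal H$ and automorphism group $G=\mathcal H^\times=G_{24}$. We have $X_C=G\backslash\MS$, and the stabilizer of $Gx$ is $G\cap x^{-1}Gx$. The subgroups of $G$ containing $-1$ are, up to conjugacy, $C_2$, $C_4$, $C_6$, $Q_8$, and $G$. Put
\[ K_0=\MS,\qquad K_1=\ZZ_2[i]^\times,\qquad K_2=\ZZ_2^\times. \]

\begin{lem}\label{lem:stab}
Let $p=2$. For $n=0,1,2$, the stabilizer of $Gx$ has order divisible by $2^{n+1}$ if and only if $x\in GK_nG$. The group $Q_8$ is not a stabilizer.
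\end{lem}

\begin{proof}
The case $n=0$ is clear. For $n=1$, all elements of order four in $G$ are conjugate to $i$, whose centralizer in $\MS$ is $K_1$.

For $n=2$, the stabilizer contains $Q_8$ exactly when $x$ normalizes $Q_8$. The group $G$ induces a subgroup of index two in $\Aut(Q_8)$, and conjugation by $1+i$ represents the other coset. The centralizer of $Q_8$ in the division algebra is $\QQ_2^\times$. So $x$ lies in $\QQ_2^\times G$ or $\QQ_2^\times(1+i)G$. Elements of the latter set have norm of odd valuation, so $x\in\ZZ_2^\times G$. The stabilizer is then all of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use the Eilenberg swindle. If $P$ is a retract of $T^{(\infty)}$, with complement $P'$, then
\[ P\vee T^{(\infty)}\simeq P\vee(P\vee P')^{(\infty)}\simeq T^{(\infty)}. \]
Hence a retract of $T^{(\infty)}$ which has $T^{(\infty)}$ as a retract is equivalent to $T^{(\infty)}$. This applies to $\bigvee_I\TMF_0(N)$. It also applies to $\TMF(Y^*)^{(\infty)}$, for any even cover $Y^*$ with $\add(\OO_{Y^*})=\add(W)$. We exhibit such covers, checking the condition by Lemma~\ref{lem:add} and identifying $\TMF(Y^*)$ by Lemma~\ref{lem:Z}.

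For $p\ge5$, take $Y^*=Z$. It is free, because automorphisms act faithfully on $\omega$ and $\delta$ has weight two. We get $\TMF(Y^*)\simeq T_p$.

For $p=3$, take $Y^*=Z\sqcup(Z\times\M_0(2))$. The second cover is free: automorphisms of order four negate $\delta$, and those of order three or six fix no point of order two. At the supersingular curve, $G=C_3\rtimes C_4$ and $Z_C=G/C_6$. Every subgroup containing $-1$ contains $C_2$ or $C_6$ with index prime to $3$, so $\add(\OO_{Y^*})$ contains every even cover. Conversely, $C_2$ and $C_6$ occur as stabilizers in $\M_0(4)$ and $\M_0(7)$, hence in $Y$. Since $\TMF_0(2)$ is $8$-periodic, $\TMF(Y^*)\simeq T_3$.

For $p=2$, take
\[ Y^*=\M\sqcup\M_0(5)\sqcup(Z\times\M_0(3)). \]
The last cover is free, as we saw in Section~\ref{sec:lift}. The three supersingular fibers are $G/G$, $G/C_4$, and $G/C_2$. These stabilizers occur at levels $1$, $5$, and $9$, hence in $Y$. By Lemma~\ref{lem:stab}, the only other stabilizer in $Y_C$ can be $C_6$, and $\ZZ_{(2)}[G/C_6]$ is a summand of $\ZZ_{(2)}[G/C_2]$. Finally,
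\[ \TMF(Z\times\M_0(3))\simeq\TMF_0(3)\wedge(S^0\vee S^{64}\vee S^{128}), \]
and $\TMF_0(3)$ is $48$-periodic \cite{MR}. So $\TMF(Y^*)\simeq T_2$.

It remains to treat the smash powers. The unit $\TMF\to F$ is split by $\Psi_{(1,1)}$, and it factors through some $T^n$ by compactness. Its cofiber is thus a retract of $T^{(\infty)}$ having $T^{(\infty)}$ as a retract. This gives $\TMF\wedge\overline{\tmf}\simeq T^{(\infty)}$.

Next, $T$ is a retract of $T\wedge_{\TMF}T=\TMF(Y\times Y)$, and the latter lies in $\add(T)$. For odd $p$ we saw that this holds for every even cover. For $p=2$ it holds because the subgroups of $G$ which contain $-1$ and differ from $Q_8$ are closed under intersection. Hence $T^{(\infty)}\wedge_{\TMF}T^{(\infty)}\simeq T^{(\infty)}$, and the last assertion follows by induction.
\end{proof}

We record three consequences. The second identifies which two-variable modular forms come from homotopy.

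\begin{cor}\label{cor:pure}
Let $p$ be any prime, and let $\Sigma$ be dense.
\begin{enumerate}
\item For every $\TMF$-module $P$, the group $\pi_*(F\wedge_{\TMF}P)$ injects into $\prod_\Sigma\pi_*(\TMF_0(N)\wedge_{\TMF}P)$.
\item A section $f\in H^0(\M,\B\otimes\omega^t)$ lifts to $\pi_{2t}F$ if and only if $\psi_\gamma(f)$ lifts to $\pi_{2t}\TMF_0(N)$ for every $\gamma=(d,N)\in\Sigma$.
\item The spectrum of stable operations $\Hom(\TMF,\TMF)$ is equivalent to $\prod_I\TMF_0(N)$.
\end{enumerate}
\end{cor}

\begin{proof}
Each class in (1) comes from some $T^n\wedge_{\TMF}P$, so Theorem~\ref{thm:top}(1) applies. In (2), the section $f$ lies in some $W^n\otimes\omega^t$. It equals $\rho\psi_{\Sigma_0}(f)$ for a finite $\Sigma_0\subseteq\Sigma$ and a map $\rho$ which lifts to spectra. For (3), apply $\Hom_{\TMF}(-,\TMF)$ to Theorem~\ref{thm:A} and use the self-duality of $\TMF_0(N)$.
\end{proof}

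\section{Faithful families of level structures}\label{sec:faithful}

\emph{In this section $p=2$, and $C$ is the supersingular curve.} Note that $\Gamma_\Sigma$ is stable under left and right multiplication by $G$, and that $D_\Sigma=G\backslash\Gamma_\Sigma$.

\begin{lem}\label{lem:crit}
The set $\Sigma$ is dense if and only if it satisfies condition (4) of Theorem~\ref{thm:B}.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:stab}, $\Sigma$ is dense exactly when $\Gamma_\Sigma\cap GK_nG$ is dense in $GK_nG$ for $n=0,1,2$. This clearly follows from (4). Conversely, $GK_nG$ is the intersection of $\MS$ with finitely many linear subspaces of equal dimension, one of which is the span of $K_n$. The others meet $K_n$ in a closed nowhere dense set. Away from that set $K_n$ is open in $GK_nG$, so $\Gamma_\Sigma\cap K_n$ is dense in $K_n$.
\end{proof}

The necessity of density comes from the order of $\nu$. Choose $J\in\pi_0\TMF$ to be the product of $\Delta^{-8}$ and the $24$th power of a class in $\pi_8\tmf$ lifting $c_4$. Then $J$ lifts $j^8$. We have $8\nu=0$, and $J\nu=0$ because $\pi_{11}\tmf=0$ \cite{Bau}.

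If $\chi\in\pi_0\TMF_0(N)$ is idempotent modulo $(8,J)$, it takes a value $\chi(y)\in\{0,1\}$ at each supersingular point $y\in\M_0(N)_C$.

\begin{lem}\label{lem:nu}
For such $\chi$ and for $n=0,1,2$, the class $2^n\chi\nu\in\pi_3\TMF_0(N)$ is nonzero if and only if there is a point $y$ with $\chi(y)=1$ and $2^{n+1}$ dividing $|G_y|$.
\end{lem}

\begin{proof}
The group $\pi_3\TMF_0(N)$ is finitely generated over $R$, and its $(2,j)$-adic completion is $\pi_3\TMF_0(N)_{K(2)}$. So the classes killed by $(8,J)$ inject into the $K(2)$-localization. Let $\bar E_2$ be Morava $E$-theory over $\bar\FF_2$. Then
\[ \TMF_0(N)_{K(2)}\simeq\Big(\prod_{y\in G\backslash\M_0(N)_C}\bar E_2^{hG_y}\Big)^{h\mathrm{Gal}}, \]
and by Galois descent its homotopy injects into that of the product. In the factor indexed by $y$, the ring $\pi_0$ is local, so $\chi\nu$ maps to $\chi(y)\nu$.

It remains to see that the order of $\nu$ in $\pi_3\bar E_2^{hG_y}$ is the $2$-part of $|G_y|$. For $N=1,5,3$ there is a single factor, with stabilizer $G$, $C_4$, $C_6$ respectively. The order of $\nu$ is $8$ in $\TMF$ \cite{Bau}, $4$ in $\TMF_0(5)$ \cite[\S2]{BO}, and $2$ in $\TMF_0(3)$ \cite[\S4]{MR}. (The lower bound for $\TMF_0(5)$ also follows because $2\nu$ transfers to $12\nu\ne0$ in $\pi_3\TMF$.) Restriction from $C_6$ to $C_2$ is injective, since the index is odd. By Lemma~\ref{lem:stab} there are no other cases.
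\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Lemma~\ref{lem:crit} and Corollary~\ref{cor:pure} give (4)$\Rightarrow$(3), and (3)$\Rightarrow$(2)$\Rightarrow$(1) is immediate.

Suppose that (4) fails. Then there are $n\in\{0,1,2\}$ and $x\in X_C$ such that $2^{n+1}$ divides $|G_x|$, but $x$ is not in the closure $D$ of
\[ \{y\in D_\Sigma:2^{n+1}\text{ divides }|G_y|\}. \]
The closed set $D$ is stable under $G$ and under $\mathrm{Gal}(\bar\FF_2/\FF_2)$.

The map $\pi_0F\to H^0(\M,\B)$ is surjective, by Theorem~\ref{thm:top} and Proposition~\ref{prop:lift}. Its kernel is nilpotent, by the vanishing line. The ring $H^0(\M,\B)$ is the ring of $GL_2(\FF_3)$-invariants in the sections of $\B$ over the affine scheme $\M(3)$, so its spectrum is the corresponding orbit space. It follows that $\Spec\pi_0F/(8,J)$ is the profinite space obtained by dividing $X_C$ by $G$ and the Galois group. We can therefore choose $\chi\in\pi_0F$, idempotent modulo $(8,J)$, with value $0$ on $D$ and value $1$ near $x$.

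Consider $2^n\chi\nu\in\pi_3F$. By Lemma~\ref{lem:nu}, it is killed by $\Psi_\gamma$ for every $\gamma\in\Sigma$. By Lemma~\ref{lem:full}, some $\gamma'\in I$ gives a point $y$ with $\chi(y)=1$ and $G_y=G_x$. Lemma~\ref{lem:nu} then shows that $\Psi_{\gamma'}(2^n\chi\nu)\ne0$. So $2^n\chi\nu$ is a nonzero element of the kernel of $\Psi_\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The norm $\MS\to\ZZ_2^\times$ is surjective. Behrens and Lawson \cite{BL} show that for every odd prime $\ell$, the norm one elements of $\mathcal H[1/\ell]$ are dense in its kernel. Every prime is a norm from $\mathcal H$. Hence, for nonempty $\mathcal L$, the closure of $\mathcal H[1/\mathcal L]^\times$ in $\MS$ is the preimage of the closed subgroup of $\ZZ_2^\times$ generated by $\mathcal L$.

(1) The norms of the elements of $\Gamma_\Sigma$ lie in the union of the closures of the groups $\ell^\ZZ$. This is a finite union of closed subgroups isomorphic to $\ZZ_2$, so it is closed and omits $-1$. Thus $\Gamma_\Sigma$ is not dense in $\MS$.

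Before proving (2) and (3), we note that $\ZZ[i][1/\ell]^\times$ is dense in $K_1$ whenever $\ell\equiv5\pmod8$. Put $U_r=1+(1+i)^r\ZZ_2[i]$. Then $K_1=\mu_4\times U_3$, the squares in $U_3$ form $U_5$, and $U_3/U_5$ has order four. Write $\ell=\pi\bar\pi$ with $\pi\in U_3$. We have $\ell\in U_4\setminus U_5$. We also have $\pi\notin U_4$, because norms from $U_4$ are $1$ modulo $8$. So $\pi$ and $\ell$ generate $U_3$ topologically. Note also that $\pm\ell^\ZZ$ is dense in $K_2$.

(2) The set $\Gamma_\Sigma$ contains $\mathcal H[1/5]^\times$, so the conditions for $K_1$ and $K_2$ hold. It also contains $\mathcal H[1/5]^\times(1+i+j)$. These two cosets are dense in the sets of elements of norm $1$ and $3$ modulo $4$, respectively.

(3) Here $\Gamma_\Sigma=\mathcal H[1/\mathcal L]^\times$. If $\mathcal L$ contains primes of both kinds, then it generates $\ZZ_2^\times$ topologically, and all three conditions hold. If it contains no prime $\equiv3\pmod4$, then all norms are $1$ modulo $4$, and the condition for $K_0$ fails. Suppose it contains no prime $\equiv5\pmod8$. The norm of an element of $\ZZ[i][1/\mathcal L]^\times$ is a product of powers of split primes in $\mathcal L$ and even powers of inert ones, so it is $1$ modulo $8$. Since $2+i$ has norm $5$, the condition for $K_1$ fails.
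\end{proof}

\end{document}
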